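\documentclass[12pt]{amsart}
\usepackage{fullpage}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{quest}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{rk}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\St}{{\rm St}}
\newcommand{\Aut}{{\rm Aut}}
\newcommand{\Stab}{{\rm Stab}}
\newcommand{\HB}{{\rm HB}}
\newcommand{\Zz}{{\bf Z}}

\begin{document}

\title{Commensurators of residually finite tree lattices and right-angled Moufang twin buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\footnotesize
{\bf Abstract:~}
P. Abramenko and B. R\'emy proved density theorems for commensurators of tree lattices
of Nagao type whose root groups commute. We show that for every residually finite tree
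lattice, the closure of the commensurator consists of all automorphisms preserving its
orbits of oriented edges. For geometrically finite lattices of thick trees we
characterize essential density in terms of the cusp groups, and for lattices of Nagao
type with residually finite cusp group we compute the closure. We also prove that in
every thick locally finite Moufang twin building of right-angled type, the commensurator
of a negative chamber stabilizer is dense in the group of type-preserving automorphisms
of the positive half.
}

\section*{Introduction}

Let $T$ be an infinite locally finite tree, with vertex set $VT$ and set of oriented
edges $ET$. Let $G:=\Aut(T)$, and let $G^\circ$ be the subgroup of type-preserving
automorphisms. A {\it $T$-lattice} is a subgroup $\Gamma$ of $G$ with finite vertex
stabilizers such that $\sum_{x\in\Gamma\backslash VT}|\Gamma_x|^{-1}<\infty$. We write
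$C(\Gamma)$ for its commensurator in $G$. In view of G.A. Margulis' criterion for
lattices in semisimple groups, density of $C(\Gamma)$ serves as a definition of
arithmeticity. We call $C(\Gamma)$ {\it essentially dense} if its closure
$\overline{C(\Gamma)}$ contains $G^\circ$.

\begin{quest}
\label{q-dense}
For which $T$-lattices $\Gamma$ is $C(\Gamma)$ essentially dense?
\end{quest}

For uniform lattices density always holds, by work of H. Bass and R. Kulkarni \cite{BK}
and Y. Liu \cite{Liu}; see \cite{LBR,LB} for recent results on the structure of these
commensurators. Non-uniform lattices may have a discrete commensurator
\cite[Chapter 10]{BL}. Non-uniform examples with dense commensurator were found by
M. Burger and Sh. Mozes \cite{BM} and by Sh. Mozes \cite{Moz}, who treated
${\rm PSL}_2({\bf F}_p[t^{-1}])$.

The strongest results we know of in the non-uniform case are those of P. Abramenko and
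B. R\'emy \cite{AR}. They concern lattices of {\it Nagao type}, which have a ray
$(x_i)_{i\geq0}$ as fundamental domain, with increasing stabilizers
$\Gamma_1<\Gamma_2<\cdots$. Let $L$ be the group of automorphisms preserving the level,
that is, the projection to this ray. Theorem 4 of \cite{AR} says that $C(\Gamma)\cap L$
is dense in $L$ if $\Gamma$ is {\it directly split}, meaning that
$\Gamma_i=H_0\ltimes(U_1\times\cdots\times U_i)$ for all $i>0$. Essential density is
deduced for the lattices attached to Moufang twin trees in which prenilpotent pairs of
root groups commute (condition (Comm)). Three problems are left open there: to remove the
commutation hypotheses, to decide when $C(\Gamma)$ is contained in $L$, and to treat
right-angled Fuchsian twin buildings \cite[Question 8]{AR}. We address all three.

\vskip 3mm

For a subgroup $H$ of $G$, consider the closed subgroup
$$L(H):=\{g\in G\mid g.e\in H.e \hbox{ for all } e\in ET\}.$$
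This is the group $G_H$ of \cite{BK}. If $\Gamma$ is of Nagao type, then $L(\Gamma)=L$.
A tree is {\it thick} if all its degrees are at least $3$. Our first result makes no
assumption on the shape of the quotient graph.

\begin{theorem}
\label{th-closure}
Let $\Gamma$ be a $T$-lattice.
\begin{enumerate}
\item[(i)] If $\Gamma$ is residually finite, then $C(\Gamma)\cap L(H)$ is dense in
$L(H)$ for every group $H$ with $\Gamma\leq H\leq C(\Gamma)$. In particular,
$C(\Gamma)\cap L(\Gamma)$ is dense in $L(\Gamma)$, and
$\overline{C(\Gamma)}=L\bigl(C(\Gamma)\bigr)$.
\item[(ii)] Conversely, if $T$ is thick and $\overline{C(\Gamma)}$ contains
$L(\Gamma)\cap G^\circ$, then $\Gamma$ is residually finite.
\end{enumerate}
\end{theorem}

Thus for a thick biregular tree, $C(\Gamma)$ is essentially dense if and only if $\Gamma$
is residually finite and $C(\Gamma)$ is transitive on the oriented edges with origin of a
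given type. It remains to find the orbits of $C(\Gamma)$. We study them for
{\it geometrically finite} lattices, whose quotient is a finite graph with finitely many
cuspidal rays attached (\ref{ss-cusps}). A {\it cusp ray} is a geodesic ray of $T$
converging to a cusp.

\begin{definition}
\label{def-similar}
Two cusp rays $(x_n)$ and $(x'_n)$, converging to $\xi$ and $\xi'$, are {\rm similar} if
there is an isomorphism $\theta:N\to N'$ between finite index subgroups of $\Gamma_\xi$
and $\Gamma_{\xi'}$ such that $\theta(N\cap\Gamma_{x_n})=N'\cap\Gamma_{x'_n}$ for all
large $n$. An integer $s$ is a {\rm period} of $\xi$ if $(x_n)$ is similar to
$(x_{n+s})$.
\end{definition}

Similarity is an equivalence relation, and the periods of a cusp form a subgroup of
$\Zz$. The next theorem answers Question \ref{q-dense} for all geometrically finite
lattices of thick trees. When there are no cusps, it is Y. Liu's theorem for these trees.

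\begin{theorem}
\label{th-gf}
Let $\Gamma$ be a geometrically finite lattice of a thick tree $T$.
\begin{enumerate}
\item[(i)] Assume that $T$ is biregular. Then $C(\Gamma)$ is essentially dense if and
only if $\Gamma$ is residually finite and every cusp has a non-zero period. If in
addition $T$ is regular and every cusp has an odd period, then $C(\Gamma)$ is dense in
$G$.
\item[(ii)] Assume that $T$ is not biregular, and let $H$ be $G^\circ$ or $G$. Then $H$
permutes the cusps, and $\overline{C(\Gamma)}$ contains $H$ if and only if $\Gamma$ is
residually finite and every cusp ray is similar to each of its images under $H$.
\end{enumerate}
\end{theorem}

\begin{cor}
\label{cor-Nagao}
Let $\Gamma$ be of Nagao type, and set $\Gamma_\infty:=\bigcup_{i>0}\Gamma_i$.
\begin{enumerate}
\item[(i)] The group $C(\Gamma)\cap L$ is dense in $L$ if and only if $\Gamma_\infty$ is
residually finite.
\item[(ii)] Assume that this holds. If $T$ is not biregular, then
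$\overline{C(\Gamma)}=G$. If $T$ is biregular, then $\overline{C(\Gamma)}$ is $L$ if the
only period is $0$, is $G$ if there is an odd period, and is $G^\circ$ otherwise.
\item[(iii)] If $\Gamma$ is directly split, then $\Gamma_\infty$ is residually finite,
and $s$ is a period if and only if $U_{i+s}\simeq U_i$ for all large $i$.
\end{enumerate}
\end{cor}

We then turn to twin buildings. The commensurators of the standard uniform lattices of
right-angled buildings are dense, by F. Haglund \cite{Hag} and by A. Kubena and A. Thomas
\cite{KT}; see also the survey \cite{FHT}. Here is a non-uniform counterpart.

\begin{theorem}
\label{th-twin}
Let $\Delta_\pm$ be a thick locally finite Moufang twin building of right-angled type and
finite rank. Let $\Gamma$ be the stabilizer of a negative chamber in the group generated
by the root groups. Then the closure of the commensurator of $\Gamma$ in $\Aut(\Delta_+)$
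contains the group $\Aut^\circ(\Delta_+)$ of all type-preserving automorphisms.
\end{theorem}

For twin trees this removes (Comm) from \cite[Theorem 7]{AR}. For Fuchsian buildings it
answers \cite[Question 8]{AR} affirmatively, up to symmetries of the Coxeter diagram. The
restriction to type-preserving automorphisms is needed already for twin trees (Example
\ref{ex-type}).

\vskip 3mm

Several ideas below have antecedents. Building common covers by gluing local pieces goes
back to F.T. Leighton \cite{Lei} and to \cite{BK}; see \cite{Woo} for the viewpoint of
gluing equations. Our weights are a version of the fractional isomorphisms of graph
theory \cite{RSU}. The operators of \ref{ss-biregular} are J. Bernstein's central
elements of an Iwahori--Hecke algebra \cite{Lus}. The argument for Theorem
\ref{th-closure} (ii) is a familiar one, compare \cite{CM}. The twists of
\ref{ss-twist} resemble bending \cite{JM}, and separability of wall stabilizers is
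central in \cite{Hag} as well.

Our results leave the following question open.

\begin{quest}
Is there an intrinsic description of the $C(\Gamma)$-orbits of edges when $\Gamma$ is not
geometrically finite? When $\Gamma$ is geometrically finite with several cusps and $T$ is
regular, exactly when does $C(\Gamma)$ exchange the types?
\end{quest}

Section \ref{s-gluing} sets up the gluing construction and proves Theorem
\ref{th-closure}. Section \ref{s-gf} proves Theorem \ref{th-gf} and Corollary
\ref{cor-Nagao}. Section \ref{s-twin} contains the proof of Theorem \ref{th-twin}, which
is independent of the first two sections, and ends with examples.

\section{Gluing and the closure of the commensurator}
\label{s-gluing}

Throughout this section $\Gamma$ is a $T$-lattice. We write $\bar e$ for the reverse of
an edge $e$, and $\St(v)$ for the set of edges with origin $v$. Since covolume is
multiplied by the index, a subgroup of $\Gamma$ is a lattice if and only if it has finite
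index.

\subsection{Pieces}
\label{ss-pieces}
We construct elements of $C(\Gamma)$ by assembling their graphs from parts.

\begin{definition}
A {\rm piece} $F$ consists of a set of vertices, a set of edges, an origin map, and a
reversal involution defined on some of the edges; the other edges are called {\rm loose}.
It comes with two maps $p_1,p_2:F\to T$ and an action of $\Gamma\times\Gamma$, all
compatible with origins and reversal, such that:
\begin{enumerate}
\item[(a)] $p_i((\gamma_1,\gamma_2).z)=\gamma_i.p_i(z)$ for every vertex or edge $z$;
\item[(b)] $p_i$ maps the edges with origin $y$ bijectively onto $\St(p_i(y))$;
\item[(c)] the sum of $|\Stab(y)|^{-1}$ over the orbits of vertices $y$ is finite;
\item[(d)] the action on loose edges is free and has finitely many orbits.
\end{enumerate}
For $e,e'\in ET$, we denote by $k_F(e,e')$ the number of edges of $F$ above $(e,e')$. The
piece is {\rm balanced} if $k_F(e,e')=k_F(\bar e,\bar e')$ for all $e,e'$.
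\end{definition}

The numbers $k_F(e,e')$ are finite by (c), and they add under disjoint unions. A piece
without loose edges is balanced.

\begin{lemma}
\label{lemma-glue}
Let $F$ be a balanced piece, and let $B$ be a set of vertices of $F$ connected by
non-loose edges. Then there is $c\in C(\Gamma)$ such that $c.p_1(z)=p_2(z)$ for every
edge $z$ with origin in $B$, and $k_F(e,c.e)>0$ for all $e\in ET$.
\end{lemma}

{\it Proof.~}
Reversal matches the non-loose edges above $(e,e')$ with those above
$(\bar e,\bar e')$. Hence there are equally many loose edges above these two pairs. By
(d), this number is $|\Gamma_e||\Gamma_{e'}|$ times the number of orbits of loose edges
above the orbit of $(e,e')$.

Take two copies of $F$. We can therefore match the orbits of loose edges of the first
copy with those of the second, so that matched orbits have representatives $z$ and $z'$
above pairs $(e,e')$ and $(\bar e,\bar e')$. Declare $\gamma.z$ and $\gamma.z'$ to be
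reverse to each other for all $\gamma\in\Gamma\times\Gamma$. This is consistent because
the action is free.

We obtain a graph on which $p_1$ and $p_2$ are coverings of $T$. Let $Y$ be the component
containing the first copy of $B$. Both maps are isomorphisms from $Y$ onto $T$, and we
set $c:=p_2\circ(p_1|_Y)^{-1}$. By (a), every element of the stabilizer $\Sigma$ of $Y$
has the form $(\gamma,c\gamma c^{-1})$. By (c), $\Sigma$ has finite covolume on $Y$. So
its two projections are lattices contained in $\Gamma$, and they have finite index. As
they are conjugate by $c$, we have $c\in C(\Gamma)$. The other assertions hold by
construction.
\qed\vskip 3mm

All our pieces are disjoint unions of pieces of the following kind. Let $N\leq\Gamma$
preserve a set $Y\subseteq VT$, and let $\theta:N\to\Gamma$ be a homomorphism. Let
$\phi$ be a $\theta$-equivariant map to $T$ from the subgraph formed by the edges meeting
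$Y$, which maps $\St(y)$ bijectively onto $\St(\phi(y))$ for each $y\in Y$. Consider the
triples $(\alpha,\beta,z)$, where $\alpha,\beta\in\Gamma$ and $z$ is a vertex of $Y$ or
an edge with origin in $Y$. We let $F(Y,N,\phi)$ be their quotient by
$$(\alpha,\beta,z)\sim(\alpha\nu^{-1},\beta\theta(\nu)^{-1},\nu.z)\qquad(\nu\in N),$$
with $p_1(\alpha,\beta,z):=\alpha.z$ and $p_2(\alpha,\beta,z):=\beta.\phi(z)$. The loose
edges are those coming from edges which leave $Y$. This is a piece provided that
$\sum_{y\in N\backslash Y}|N_y|^{-1}<\infty$ and that $N$ acts freely, with finitely many
orbits, on the edges leaving $Y$.

In particular, any bijection $\phi:\St(v)\to\St(v')$ gives a piece
$Q(\phi):=F(\{v\},1,\phi)$. Let $[\phi]$ be the permutation matrix of $\phi$, seen as a
function on $ET\times ET$ supported on $\St(v)\times\St(v')$. Then
\begin{equation}
\label{eq-star}
k_{Q(\phi)}(e,e')=\sum_{\alpha,\beta\in\Gamma}[\phi](\alpha^{-1}.e,\beta^{-1}.e'),
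\end{equation}
which depends linearly on $[\phi]$. We combine this with K\H{o}nig's theorem: a square
matrix of non-negative integers whose rows and columns all have the same sum is a sum of
permutation matrices.

\subsection{Density}

{\it Proof of Theorem \ref{th-closure} (i).~}
Let $g\in L(H)$, and let $B$ be the vertex set of a finite subtree. For each $v\in B$ and
$e\in\St(v)$, choose $c_e\in H$ with $c_e.e=g.e$. Note that $c_e.v=g.v$. By residual
finiteness there is a finite index subgroup $N$ of $\Gamma\cap G^\circ$ such that $N_v=1$
for all $v\in B$, and $c_eNc_e^{-1}\leq\Gamma$ for all the chosen $c_e$.

The piece $F_e:=F(VT,N,c_e)$ has no loose edge. No two vertices of $N.v$ are adjacent,
and $N_v=1$. So $F'_e:=F(VT\setminus N.v,N,c_e)$ is a piece too, and
$$k_{F_e}=k_{F'_e}+k_{Q(c_e|\St(v))}.$$

Fix $v\in B$. The matrix $\sum_{e\in\St(v)}[c_e|\St(v)]$ has all row and column sums
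equal to $\deg v$, and its entries at the positions $(e,g.e)$ are positive. Subtracting
$[g|\St(v)]$ and applying K\H{o}nig's theorem, we find bijections
$\phi_{v,j}:\St(v)\to\St(g.v)$ with
$$\sum_{e\in\St(v)}[c_e|\St(v)]=[g|\St(v)]+\sum_j[\phi_{v,j}].$$

Let $F$ be the disjoint union of $F(B,1,g)$, of all the $Q(\phi_{v,j})$ and of all the
$F'_e$. We have $k_{F(B,1,g)}=\sum_{v\in B}k_{Q(g|\St(v))}$. So (\ref{eq-star}) gives
$k_F=\sum_ek_{F_e}$, and $F$ is balanced. Lemma \ref{lemma-glue} provides
$c\in C(\Gamma)$ which agrees with $g$ on $B$. Moreover, $k_{F_e}(a,a')>0$ implies
$a'\in\Gamma c_e\Gamma.a\subseteq H.a$. Hence $c\in L(H)$.

The last assertions are the cases $H=\Gamma$ and $H=C(\Gamma)$.
\qed

\subsection{Necessity of residual finiteness}
We first recall some standard dynamics.

\begin{lemma}
\label{lemma-minimal}
If $T$ is thick, then $\Gamma$ preserves no proper subtree and fixes no end. Every
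half-tree contains a $\Gamma$-translate of any given half-tree.
\end{lemma}

{\it Proof.~}
We may assume $\Gamma\leq G^\circ$. A component of the complement of an invariant subtree
is infinite, has a finite stabilizer and is disjoint from its other translates. It would
thus contribute infinitely to the covolume.

Suppose that $\Gamma$ fixes an end. If all its elements are elliptic, it preserves the
horoballs at that end, which is impossible. Otherwise, conjugating by a hyperbolic
element shows that the increasing finite stabilizers along a ray to that end have bounded
order. Then $\Gamma$ is finite-by-cyclic and preserves a line, which is impossible too.

It follows that every edge lies on the axis of a hyperbolic element. Given half-trees $D$
and $D_0$, choose hyperbolic elements $a$ and $b$ with attracting ends in $\partial D$
and outside $\partial D_0$, respectively. Some translate of the repelling end $a^-$ of
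$a$ is not the repelling end of $b$, and a power of $b$ moves it out of $\partial D_0$.
So $a^-\notin\partial(\gamma.D_0)$ for some $\gamma\in\Gamma$. Then
$a^n\gamma.D_0\subseteq D$ for large $n$.
\qed\vskip 3mm

{\it Proof of Theorem \ref{th-closure} (ii).~}
Set $L^\circ:=L(\Gamma)\cap G^\circ$. If $\Gamma\cap G^\circ$ acts freely on $ET$, it is
a free product of finite groups and a free group, so $\Gamma$ is residually finite.
Otherwise some $\gamma\neq1$ in $\Gamma$ fixes an oriented edge. Acting by $\gamma$ on a
suitable side of this edge and trivially on the other side, we get a non-trivial element
of $L^\circ$ supported in a half-tree. By Lemma \ref{lemma-minimal}, every half-tree
supports such an element.

Let $\Theta$ be the intersection of the finite index subgroups of $\Gamma$. It is
normalized by $C(\Gamma)$. Being discrete, it is normalized by $\overline{C(\Gamma)}$,
hence by $L^\circ$, and each of its elements has an open centralizer in $L^\circ$.

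Suppose that $1\neq m\in\Theta$. Then $m$ commutes with the fixator in $L^\circ$ of some
finite subtree $B$. Since $m$ moves an end, there is a half-tree $D$ disjoint from $B$
and from $m.D$. A non-trivial element of $L^\circ$ supported in $D$ fixes $B$ and does
not commute with $m$. This contradiction shows that $\Theta=1$.
\qed

\section{Geometrically finite lattices}
\label{s-gf}

In this section $T$ is thick.

\subsection{Cusps}
\label{ss-cusps}
A {\it height function} at an end $\xi$ is a function $VT\to\Zz$ which increases by $1$
along each edge pointing towards $\xi$. Such edges are called {\it upward}. Every vertex
has one {\it upper} neighbor, and its other neighbors are {\it lower}. We use geometric
finiteness in the following form, see \cite{Pau}.

\begin{definition}
\label{def-gf}
A $T$-lattice $\Gamma$ is {\rm geometrically finite} if there are finitely many
$\Gamma$-orbits of ends, the {\rm cusps}, and a $\Gamma$-equivariant family of height
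functions $h_\xi$ at the cusps, such that:
\begin{enumerate}
\item[(a)] the horoballs $\HB(\xi):=\{h_\xi\geq0\}$ are pairwise disjoint;
\item[(b)] $\Gamma_\xi$ is transitive on the horosphere $\{h_\xi=n\}$ for each $n\geq0$;
\item[(c)] there are finitely many $\Gamma$-orbits of vertices outside the horoballs.
\end{enumerate}
\end{definition}

An edge contained in a horoball is a {\it cusp edge}. The other edges are {\it core
edges}, and they form finitely many orbits.

Let $(x_n)_{n\geq0}$ be an upward ray with $h_\xi(x_n)=n$. The groups $\Gamma_{x_n}$
increase, their union is $\Gamma_\xi$, and
$[\Gamma_{x_n}:\Gamma_{x_{n-1}}]=\deg x_n-1$ for $n\geq1$. If $N$ has finite index in
$\Gamma_\xi$, then $\Gamma_\xi=N\Gamma_{x_n}$ for large $n$, so $N$ is transitive on all
high horospheres. Hence a finite index subgroup of $\Gamma$ is geometrically finite, with
the same cusps and smaller horoballs. It also has the same commensurator and the same
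similarity relation. In the proof of Theorem \ref{th-gf} we may and shall assume
$\Gamma\leq G^\circ$.

\begin{rk}\rm
\label{rk-rf}
The group $\Gamma$ is the fundamental group of a finite graph of groups with finite edge
groups, whose vertex groups are finite or cusp stabilizers. It is standard that such a
group is residually finite if and only if its vertex groups are (for amalgams, see
\cite{Bau}). So residual finiteness in Theorem \ref{th-gf} is also a condition on the
cusps alone.
\end{rk}

\begin{lemma}
\label{lemma-cusp}
Every $c\in C(\Gamma)$ maps a cusp ray $(x_n)$ to a similar cusp ray.
\end{lemma}

{\it Proof.~}
Let $\xi$ be the end of the ray. The group $N:=\Gamma_\xi\cap c^{-1}\Gamma c$ has finite
index in $\Gamma_\xi$, so the order of $\Gamma_{c.x_n}$ tends to infinity. By (a) and
(c), the ray $(c.x_n)$ eventually stays in a single horoball, and so converges to its
center $\xi'$. Conjugation by $c$ maps $N$ onto $\Gamma_{\xi'}\cap c\Gamma c^{-1}$ and is
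the required isomorphism.
\qed

\subsection{Weights}
\label{ss-weights}
We now show that rational solutions of the gluing equations are enough to produce
elements of $C(\Gamma)$.

\begin{definition}
A {\rm weight} is a $(\Gamma\times\Gamma)$-invariant function
$k:ET\times ET\to{\bf Q}_{\geq0}$ such that $k(\bar e,\bar e')=k(e,e')$, and such that
for all vertices $v,v'$ the rows and columns of the matrix $k|_{\St(v)\times\St(v')}$ all
have the same sum.

Let $r=(x_n)$ and $r'=(x'_n)$ be cusp rays, with successive edges $e_n$ from $x_n$ to
$x_{n+1}$ and $e'_n$ from $x'_n$ to $x'_{n+1}$. The {\rm strip} $S(r,r')$ is the union of
the $(\Gamma\times\Gamma)$-orbits of the pairs $(e_n,e'_n)$ and $(\bar e_n,\bar e'_n)$.
It is {\rm admissible} if $r$ and $r'$ are similar.
\end{definition}

Up to finitely many orbits, a strip is determined by the $\Gamma$-orbits of the two cusps
and the eventual difference between the heights of $x_n$ and $x'_n$. Strips for which
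these data differ share only finitely many orbits.

\begin{prop}
\label{prop-realize}
Assume that $\Gamma$ is residually finite. Let $k$ be a weight whose support is contained
in the union of finitely many $(\Gamma\times\Gamma)$-orbits and finitely many admissible
strips. If $k(e,e')>0$, then $e'\in C(\Gamma).e$.
\end{prop}

{\it Proof.~}
By Lemma \ref{lemma-glue}, it suffices to show that a positive multiple of $k$ is $k_F$
for some piece $F$, since $F$ is then balanced. We may assume that the data of the strips
are pairwise different. Consider one strip $S(r,r')$, with cusps $\xi,\xi'$ and
isomorphism $\theta:N\to N'$. Let $n_0$ be large.

\vskip 3mm

(1) {\it A piece for the strip.}
For $n\geq n_0-1$, the groups $N$ and $N'$ are transitive on the horospheres through
$x_n$ and $x'_n$. So $\phi(\nu.x_n):=\theta(\nu).x'_n$, for $\nu\in N$, is a well-defined
$\theta$-equivariant isomorphism between the horoballs bounded by the horospheres through
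$x_{n_0-1}$ and $x'_{n_0-1}$. In particular, $x_n$ and $x'_n$ have the same degree
$q_n+1$ for $n\geq n_0$.

Choose a normal subgroup $N_1$ of finite index in $N$ which meets $\Gamma_{x_{n_0-1}}$
trivially, and let $Y$ be the set of vertices of height at least $h_\xi(x_{n_0})$. Then
$N_1$ acts freely, with finitely many orbits, on the edges leaving $Y$, and it has finite
covolume on $Y$. Thus $F_0:=F(Y,N_1,\phi)$ is a piece.

\vskip 3mm

(2) {\it Comparison with $k$.}
Set $w_n:=k(e_n,e'_n)$, and consider the matrix of $k$ on $\St(x_n)\times\St(x'_n)$ for
$n\geq n_0$. Its entry at the two upward edges is $w_n$. Its entries at two downward
edges all equal $w_{n-1}$, by invariance. The remaining entries vanish, by the assumption
on the support. Equality of the row sums gives $w_n=q_nw_{n-1}$.

The function $k_{F_0}$ is supported on the orbits of these same matrices. There it is a
non-zero invariant sum of permutation matrices which match the upward edges. Its values
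at $(e_n,e'_n)$ and $(\bar e_n,\bar e'_n)$ agree for $n\geq n_0$, because the edges above
these pairs are not loose. So it has the same form as $k$, with a positive sequence
satisfying the same recursion. Hence $k$ agrees with a non-negative rational multiple of
$k_{F_0}$ on all these matrices.

\vskip 3mm

(3) {\it The finite part.}
Subtract these multiples from $k$, one for each strip. What remains is the restriction of
$k$ to the matrices attached to finitely many orbits of pairs $(v,v')$. By K\H{o}nig's
theorem, the matrix at a representative $(v,v')$ is $\sum_\phi t_\phi[\phi]$, with
rational $t_\phi\geq0$. By invariance and (\ref{eq-star}), the restriction of $k$ to this
orbit is
$$\frac1{|\Gamma_v||\Gamma_{v'}|}\sum_\phi t_\phi\,k_{Q(\phi)}.$$
Thus $k$ is a finite non-negative rational combination of functions of the form $k_F$. We
clear denominators and take a disjoint union.
\qed\vskip 3mm

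Our weights come from operators. For a function $f$ on $ET$, set $Jf(e):=f(\bar e)$, and
let $Mf(e)$ be the mean of $f$ over the edges with the same origin as $e$. Let
$\mathcal L$ be the real Hilbert space of $\Gamma$-invariant functions on $ET$ with
$$\|f\|^2:=\sum_{e\in\Gamma\backslash ET}\frac{f(e)^2}{|\Gamma_e|}<\infty.$$
On $\mathcal L$, the operator $J$ is a self-adjoint involution and $M$ is an orthogonal
projection. The vector $\delta_e:=|\Gamma_e|\,{\bf 1}_{\Gamma.e}$ satisfies
$\langle f,\delta_e\rangle=f(e)$. The {\it kernel} of a bounded operator $K$ is the
function $k(e,e'):=\langle K\delta_{e'},\delta_e\rangle$.

\begin{lemma}
\label{lemma-kernel}
Assume that $K$ commutes with $M$ and $J$, and that its kernel $k$ is rational,
non-negative, and zero whenever the origins of $e$ and $e'$ have different degrees. Then
$k$ is a weight.
\end{lemma}

{\it Proof.~}
We have $J\delta_e=\delta_{\bar e}$, whence $k(\bar e,\bar e')=k(e,e')$. For
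$e\in\St(v)$, the vector $M\delta_e$ is the mean of the $\delta_a$ with $a\in\St(v)$. So
the identity
$\langle KM\delta_{e'},\delta_e\rangle=\langle K\delta_{e'},M\delta_e\rangle$ says that
the row of $e$ and the column of $e'$ have the same mean. The matrix is either square or
zero, so they have the same sum.
\qed

\subsection{Biregular trees}
\label{ss-biregular}
Assume that the vertices of type $i\in\Zz/2$ have degree $q_i+1$, and let $E_i$ be the
set of edges with origin of type $i$. Set $M':=JMJ$ and
$$Z:=MJ+JM-J=(M+M'-1)J.$$
The operator $Z$ is self-adjoint and commutes with $J$ and $M$ (indeed $MZ=MJM=ZM$). It
maps functions supported on $E_i$ to functions supported on $E_{i+1}$. Moreover
$Z^2=1-(M-M')^2$, so $\|Z\|\leq1$.

Let $\mathcal K$ be the span of ${\bf 1}_{E_0}$ and ${\bf 1}_{E_1}$, and let
$\mathcal H:=\ker M\cap\ker M'\subseteq\mathcal L$.

\begin{lemma}
\label{lemma-harmonic}
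We have an orthogonal decomposition $\ker(1-Z^2)=\mathcal K\oplus\mathcal H$, and $Z=J$
on $\mathcal K$. The elements of $\mathcal H$ vanish on all cusp edges. The orthogonal
projection $\Pi$ onto $\mathcal H$ has a rational kernel and commutes with $M$, with $J$
and with multiplication by ${\bf 1}_{E_0}$.
\end{lemma}

{\it Proof.~}
We have $\ker(1-Z^2)=\ker(M-M')$. If $Mf=M'f$, then this function depends only on the
origin of an edge, and also only on its terminus. So it lies in $\mathcal K$, and
$f-Mf\in\mathcal H$. Since $M=M'=1$ on $\mathcal K$, the first assertion follows.

Let $f\in\mathcal H$, and let $e_n$ be the upward edges of a ray $(x_n)$ with
$h_\xi(x_n)=n\geq0$. Put $d:=\deg x_n-1$. For $n\geq1$, the equations $Mf=M'f=0$ at $x_n$
read $f(e_n)=-d\,f(\bar e_{n-1})$ and $f(\bar e_n)=-d\,f(e_{n-1})$. On the other hand
$|\Gamma_{e_n}|=d\,|\Gamma_{e_{n-1}}|$. So the contribution of $\{e_n,\bar e_n\}$ to
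$\|f\|^2$ is non-decreasing in $n$, and must be zero.

Thus $\mathcal H$ is defined by rational linear equations in the finite-dimensional space
of functions supported on the core edges, and $\Pi$ is rational. Finally, $\mathcal H$ is
invariant under the three self-adjoint operators mentioned.
\qed\vskip 3mm

We treat two cases at once, defining $\rho$, $Q$ and $A$ by
$$\begin{array}{llll}
\rho:=2,&Q:=q_0q_1,&A:=(q_0+1)(q_1+1)Z^2-(q_0+q_1)&\hbox{in general;}\\
\rho:=1,&Q:=q,&A:=(q+1)Z&\hbox{as a second option, if }q_0=q_1=q.
\end{array}$$
Let $p_m$ be the polynomial with integer coefficients such that
$p_m(z+Q/z)=z^m+(Q/z)^m$.

\begin{lemma}
\label{lemma-shift}
Fix a height function at any end. For $n\in\Zz$, let $u_n$ be the characteristic function
of the set of edges going from height $n$ to height $n+1$. Then
$p_m(A)u_n=u_{n-\rho m}+Q^mu_{n+\rho m}$.
\end{lemma}

{\it Proof.~}
Let $1/a_n$ be the degree at height $n$, so that $a_{n+2}=a_n$. We have
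$Mu_n=a_n(u_n+Ju_{n-1})$ and $MJu_n=(1-a_{n+1})(u_{n+1}+Ju_n)$. Therefore
$$Zu_n=a_nu_{n-1}+(1-a_{n+1})u_{n+1}+(a_n-a_{n+1})Ju_n,$$
$$Z^2u_n=a_na_{n+1}u_{n-2}+(1-a_n)(1-a_{n+1})u_{n+2}+(a_n+a_{n+1}-2a_na_{n+1})u_n.$$
In both cases this gives $Au_n=u_{n-\rho}+Qu_{n+\rho}$, and the lemma follows from the
definition of $p_m$.
\qed

\begin{prop}
\label{prop-Hecke}
Set $s:=\rho m$, and let $k_m$ be the kernel of $K_m:=p_m(A)(1-\Pi)$.
\begin{enumerate}
\item[(i)] For any given $e\in E_i$ and $e'\in E_j$, we have $k_m(e,e')>0$ for all large
$m$ such that $s\equiv i-j \bmod 2$.
\item[(ii)] For all large $m$, the function $k_m$ is a weight.
\item[(iii)] Apart from finitely many orbits, $k_m$ is supported on the strips defined by
the pairs $\bigl((x_n),(x_{n+s})\bigr)$ and $\bigl((x_{n+s}),(x_n)\bigr)$, where $(x_n)$
runs over one upward ray for each orbit of cusps.
\end{enumerate}
\end{prop}

{\it Proof.~}
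The spectrum of $A$ lies in $[-Q-1,Q+1]$, and the eigenspaces for the two endpoints add
up to $\ker(1-Z^2)$. (For $\rho=2$ we use $q_0+q_1<Q+1$.) On this space
$p_m(A)=(Q^m+1)Z^s$. For $|t|<Q+1$, both roots of $z^2-tz+Q$ have modulus less than $Q$.
So $Q^{-m}p_m(t)$ is bounded by $2$ in absolute value and tends to $0$. Let
$\Pi_{\mathcal K}$ be the orthogonal projection onto $\mathcal K$. The spectral theorem,
dominated convergence and Lemma \ref{lemma-harmonic} show that
$$Q^{-m}K_m-J^s\Pi_{\mathcal K}\longrightarrow0\quad\hbox{strongly.}$$
On $E_i\times E_j$ with $s\equiv i-j$, the kernel of $J^s\Pi_{\mathcal K}$ is the
positive constant $\|{\bf 1}_{E_0}\|^{-2}$. This proves (i).

\vskip 3mm

The operator $K_m$ is self-adjoint, so $k_m(e,e')=k_m(e',e)$. It commutes with $M$ and
$J$, and $k_m$ is rational. Since $p_m(A)$ is a polynomial in $Z$ of the same parity as
$s$, the kernel vanishes on $E_i\times E_j$ unless $s\equiv i-j$. In particular it
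vanishes when the origins have different degrees.

Let $e'$ be an upward cusp edge of $\xi$ starting at height $n\geq0$. Then
$\Pi\delta_{e'}=0$. Also ${\bf 1}_{\Gamma.e'}=\sum_{\eta\in\Gamma.\xi}u^\eta_n$, where
$u_n^\eta$ is the function of Lemma \ref{lemma-shift} for $h_\eta$. This sum is locally
finite and $p_m(A)$ has finite range, so
\begin{equation}
\label{eq-cusp}
K_m\delta_{e'}=|\Gamma_{e'}|\sum_{\eta\in\Gamma.\xi}
\bigl(u^\eta_{n-s}+Q^mu^\eta_{n+s}\bigr)\geq0.
\end{equation}
Using $J$ and the symmetry of $k_m$, we see that $k_m(e,e')\geq0$ as soon as one of
$e,e'$ is a cusp edge. The pairs of core edges form a finite set of orbits which does not
depend on $m$. On them $k_m\geq0$ for large $m$, by (i) and the vanishing above. Now
Lemma \ref{lemma-kernel} gives (ii).

Finally, (\ref{eq-cusp}) shows that if $k_m(e,e')\neq0$ and one of $e,e'$ is a cusp edge
whose two vertices have height at least $s$, then $(e,e')$ lies in one of the stated
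strips. The other pairs form finitely many orbits. This proves (iii).
\qed\vskip 3mm

{\it Proof of Theorem \ref{th-gf} (i).~}
Assume that $\Gamma$ is residually finite and that every cusp has a non-zero period. Let
$e,e'\in E_i$. Take $\rho=2$, and take $m$ large such that $2m$ is a period of every
cusp. Then the strips of Proposition \ref{prop-Hecke} are admissible, and Proposition
\ref{prop-realize} gives $e'\in C(\Gamma).e$. So $L(C(\Gamma))$ contains $G^\circ$, and
we conclude by Theorem \ref{th-closure}.

If $T$ is regular and all cusps have odd periods, take $\rho=1$ and let $m$ be a large
odd common period. The same argument applies to $e\in E_0$ and $e'\in E_1$. Thus
$C(\Gamma)$ is transitive on $ET$, and $\overline{C(\Gamma)}=G$.

\vskip 3mm

Conversely, assume that $C(\Gamma)$ is essentially dense. Then $\Gamma$ is residually
finite by Theorem \ref{th-closure} (ii), and $C(\Gamma)$ has at most two orbits of
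vertices. Suppose that a cusp $\xi$ has no non-zero period. By Lemma \ref{lemma-cusp},
the stabilizer of $\xi$ in $C(\Gamma)$ preserves $h_\xi$. So
$h'_{c.\xi}:=h_\xi\circ c^{-1}$ defines a $C(\Gamma)$-equivariant family of height
functions on the set of cusps $C(\Gamma).\xi$. The constant $h'_\eta-h_\eta$ depends only
on $\Gamma.\eta$, so it is bounded. Since a vertex lies in at most one horoball, the
function $\sup_\eta h'_\eta$ is finite. It is $C(\Gamma)$-invariant and unbounded, a
contradiction.
\qed

\subsection{Trees which are not biregular}
In this case the tree itself detects the cusps.

\begin{lemma}
\label{lemma-height}
Assume that $T$ is not biregular. Then there are a $G$-invariant function $f$ on $VT$ and
an integer $R$ such that $f-h_\xi$ is constant on $\{h_\xi\geq R\}$ for each cusp $\xi$.
\end{lemma}

{\it Proof.~}
Fix a vertex $v$. We claim that the heights $h_\xi(g.v)$ are bounded above, uniformly in
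$\xi$ and $g\in G$. In a horoball the degree is a function of the height. So if the claim
fails, each ball around $v$ admits an end such that the degree on that ball is a function
of the height at that end. By compactness of $\partial T$, there is an end $\eta$ with
this property on the whole of $T$. By Lemma \ref{lemma-minimal}, some
$\Gamma$-translate $\eta'\neq\eta$ has the same property.

Let $(y_t)_{t\in\Zz}$ be the line from $\eta'$ to $\eta$. A neighbor of $y_t$ off this
line has the same $\eta$-height as $y_{t-1}$ and the same $\eta'$-height as $y_{t+1}$.
So $\deg y_{t-1}=\deg y_{t+1}$. As every vertex has the $\eta$-height of some $y_t$, the
tree is biregular. This contradiction proves the claim.

Let $R\geq0$ exceed all these heights, and set $f(x):={\rm dist}(x,G.v)$. This function
is constant on the horosphere $\{h_\xi=R\}$. Every path from a vertex $x$ with
$h_\xi(x)\geq R$ to $G.v$ meets this horosphere, which is at distance $h_\xi(x)-R$ from
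$x$. The lemma follows.
\qed\vskip 3mm

{\it Proof of Theorem \ref{th-gf} (ii).~}
Let $f_0$ bound $f$ outside the sets $\{h_\xi>R\}$. A vertex $x$ with $f(x)>f_0$ lies in
a horoball, and its upper neighbor is the only neighbor at which $f$ is larger. Hence
every $g\in G$ maps the upward ray from $x$ to the upward ray from $g.x$. In particular
$G$ permutes the cusps.

Assume that $\overline{C(\Gamma)}$ contains $H$. Then $\Gamma$ is residually finite by
Theorem \ref{th-closure} (ii). Let $r$ be a cusp ray and $g\in H$. Some $c\in C(\Gamma)$
agrees with $g$ at a far enough vertex of $r$, hence on the rest of $r$. By Lemma
\ref{lemma-cusp}, $g.r$ is similar to $r$.

Conversely, assume the two conditions. Each level set of $f$ is a finite union of
$\Gamma$-orbits, hence so is each $H$-orbit of edges. Let $K$ be the orthogonal
projection of $\mathcal L$ onto the subspace of $H$-invariant functions. This subspace is
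preserved by $M$ and $J$, so $K$ commutes with them. Its kernel $k(e,e')$ is
$\|{\bf 1}_{H.e}\|^{-2}$ if $e'\in H.e$, and is $0$ otherwise. By Lemma
\ref{lemma-kernel} it is a weight.

If $f>f_0$ at both vertices of $e$, then $e$ or $\bar e$ lies on an upward ray $r$
starting at a vertex where $f=f_0+1$. For $g\in H$, the pair $(e,g.e)$ then lies in the
admissible strip $S(r,g.r)$. There are finitely many $\Gamma$-orbits of such rays, and
the rest of the support of $k$ consists of finitely many orbits. Proposition
\ref{prop-realize} gives $H\leq L(C(\Gamma))$, and we conclude by Theorem
\ref{th-closure}.
\qed

\subsection{Lattices of Nagao type}
Let $\Gamma$ be of Nagao type as in \cite[Section 1]{AR}, with level function $\ell$.
Thus $T$ is thick and $\Gamma=\Gamma_0*_{H_0}\Gamma_\infty$, where
$H_0=\Gamma_0\cap\Gamma_1$. The lattice is geometrically finite with one orbit of cusps.
Its horoballs are the components of $\{\ell\geq1\}$, and $\ell-1=\sup_\eta h_\eta$.

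\vskip 3mm

{\it Proof of Corollary \ref{cor-Nagao}.~}
(i) follows from Theorem \ref{th-closure} and Remark \ref{rk-rf}, since $L=L(\Gamma)$.

(ii) If $T$ is not biregular, then $L=G$ \cite[Section 1.1]{AR}. Assume that $T$ is
biregular, and let $\xi$ be the cusp of $(x_i)$. By Lemma \ref{lemma-cusp}, every element
of $C(\Gamma)$ is the product of an element of $\Gamma$ and an element which fixes $\xi$
and shifts $h_\xi$ by a period. If the only period is $0$, then $C(\Gamma)$ preserves the
family $(h_\eta)$, hence $\ell$, and $\overline{C(\Gamma)}=L$ by (i). If all periods are
even, then $C(\Gamma)\leq G^\circ$. An odd period forces $T$ to be regular. The remaining
inclusions are given by Theorem \ref{th-gf} (i).

(iii) The group $V:=\bigoplus_iU_i$ is residually finite and has finite index in
$\Gamma_\infty$. If $N$ has finite index in $V$, then
$(N\cap\Gamma_i)/(N\cap\Gamma_{i-1})\simeq U_i$ for large $i$. In Definition
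\ref{def-similar} we may shrink $N$ and $N'$ so that they lie in $V$. Hence a period $s$
satisfies $U_{i+s}\simeq U_i$ for large $i$. Conversely, such isomorphisms for $i\geq n$
define a suitable $\theta:\bigoplus_{i\geq n}U_i\to\bigoplus_{i\geq n+s}U_i$.
\qed

\section{Applications to Moufang twin buildings}
\label{s-twin}

\subsection{Right-angled buildings}
\label{ss-rab}
Let $\Delta$ be a locally finite building of right-angled type $(W,S)$, with $S$ finite.
For $s\in S$, let $s^\perp$ be the set of the other generators which commute with $s$. An
{\it $s$-wall} is a residue of type $\{s\}\cup s^\perp$. It is the direct product of an
$s$-panel and a residue of type $s^\perp$. An {\it $s$-block} is a residue of type
$S\setminus\{s\}$. If $\pi$ is the $s$-panel of a chamber $x$, the {\it wing} $X_s(x)$ is
the set of chambers whose projection to $\pi$ is $x$. We quote two facts from
\cite[Sections 2 and 3]{Cap}.

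\begin{fact}
\label{fact-rab}
Let $\pi$ be the $s$-panel of $x$, and let $R$ be the $s$-wall containing it.
\begin{enumerate}
\item[(i)] If the projection of a panel $\pi'$ to $\pi$ is not a single chamber, then
$\pi'$ is an $s$-panel of $R$. On $R$, the projection to $\pi$ is the first coordinate
of the product decomposition.
\item[(ii)] If $x$ is the projection to $R$ of a chamber $c$, and $n={\rm dist}(c,x)$,
then the ball $B(c,n+1)$ is contained in $X_s(x)\cup\pi$.
\end{enumerate}
\end{fact}

Let $\mathcal T_s$ be the connected bipartite graph on the $s$-blocks and the $s$-walls
in which a block and a wall are adjacent when they share a chamber. The neighbors of $R$
are the blocks $b_x$ containing the chambers $x\in\pi$. By Fact \ref{fact-rab} (i), the
projection to $\pi$ is constant along any gallery which does not cross an $s$-panel of
$R$. So distinct $b_x$ lie in distinct components of $\mathcal T_s\setminus\{R\}$, and
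$X_s(x)$ is the union of the blocks in the component of $b_x$. As this holds for every
wall, $\mathcal T_s$ is a tree; it is the tree-wall tree of \cite{DSS}.

The following generation property is essentially contained in \cite{Cap}.

\begin{lemma}
\label{lemma-generate}
Let $H$ be a closed chamber-transitive subgroup of $\Aut^\circ(\Delta)$. Assume that for
every $s\in S$ and every chamber $x$, each permutation of the $s$-panel of $x$ which
fixes $x$ is induced by an element of $H$ fixing $X_s(x)$ pointwise. Then
$H=\Aut^\circ(\Delta)$.
\end{lemma}

{\it Proof.~}
Let $g\in\Aut^\circ(\Delta)$ fix $B(c,n)$ pointwise. It suffices to find an element of
$Hg$ fixing $B(c,n+1)$ pointwise. Suppose that $g$ moves a chamber of $B(c,n+1)$. This
chamber lies in a panel $\pi$, of type $s$ say, on which $c$ projects to a chamber $x$ at
distance $n$ from $c$. Note that $g$ stabilizes $\pi$.

Let $z$ be the projection of $c$ to the wall of $\pi$. If $z\neq x$, then the $s$-panel
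of $z$ lies in $B(c,n)$ and projects onto $\pi$, so that $g$ fixes $\pi$ pointwise.
Hence $z=x$. Take $h\in H$ which fixes $X_s(x)$ pointwise and agrees with $g$ on $\pi$.
By Fact \ref{fact-rab} (ii), $h^{-1}g$ fixes $\pi$ pointwise and agrees with $g$ on the
rest of $B(c,n+1)$. It moves fewer chambers of this finite ball than $g$ does, and we
iterate.
\qed

\subsection{Root groups and stabilizers of walls}
Let $\Delta_\pm$ be as in Theorem \ref{th-twin}. Fix a twin apartment $\Sigma_\pm$ and
opposite chambers $c_\pm\in\Sigma_\pm$. The Moufang property is taken, as in \cite{AR},
in the form that the root groups $U_\alpha$ form an RGD-system. Let $\Lambda$ be the
group of automorphisms they generate, and let $U_-$ be generated by the $U_\alpha$ with
$c_+\notin\alpha$. The following is standard \cite{Tits}, \cite[Chapters 5 and 8]{AB}.

\begin{fact}
\label{fact-rgd}
\begin{enumerate}
\item[(i)] The group $\Lambda$ is chamber-transitive on $\Delta_+$ and on $\Delta_-$. If
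a panel of $\Delta_+$ contains a chamber $x\in\Sigma_+\cap\alpha$ and a chamber of
$\Sigma_+\setminus\alpha$, then $U_\alpha$ fixes $x$ and is simply transitive on the
other chambers of this panel.
\item[(ii)] The group $U_-$ fixes $c_-$ and is simply transitive on the chambers opposite
$c_-$.
\item[(iii)] If the reflections of $\alpha$ and $\beta$ are distinct and commute, then
$[U_\alpha,U_\beta]=1$.
\item[(iv)] {\rm (Rigidity)} A type-preserving automorphism which fixes $c_-$, $c_+$ and
all chambers adjacent to $c_+$ is trivial.
\end{enumerate}
\end{fact}

Assertion (iii) is the commutation axiom for a pair of roots with empty open interval; it
uses that $W$ is right-angled. By (ii) and (iv), $U_-$ has finite index in
$\Gamma=\Stab_\Lambda(c_-)$, so the two groups have the same commensurator $C$ in
$\Aut(\Delta_+)$. Since $\Delta_-$ is locally finite, $C$ contains $\Lambda$.

Any two chambers lie in a twin apartment, so a chamber is determined by the set of
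chambers opposite it. Hence $\Lambda$ acts faithfully on each of $\Delta_+$ and
$\Delta_-$.

\vskip 3mm

Fix $s\in S$. Let $\pi$ and $R$ be the $s$-panel and the $s$-wall of $c_+$. Let
$\alpha_s$ be the simple root of type $s$, and set $U:=U_{-\alpha_s}\leq U_-$. This group
fixes the chamber $x_0\neq c_+$ of $\pi\cap\Sigma_+$ and is transitive on
$\pi\setminus\{x_0\}$. The group $\Lambda_s:=\langle U_{\alpha_s},U_{-\alpha_s}\rangle$
is $2$-transitive on $\pi$. Let $D$ be its centralizer in $U_-$.

\begin{lemma}
\label{lemma-wall}
\begin{enumerate}
\item[(i)] The group $U$ stabilizes every $s$-panel of $R$.
\item[(ii)] The group $D$ is a finite index subgroup of $\Stab_{U_-}(R)$, and it
stabilizes each block $b_x$, $x\in\pi$.
\item[(iii)] For every finite set $\mathcal R$ of $s$-walls, there is a finite index
subgroup $N$ of $U_-$ such that every $\gamma\in N$ with $\gamma.R\in\mathcal R$ lies in
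$D$.
\end{enumerate}
\end{lemma}

{\it Proof.~}
Let $D_0$ be generated by the $U_\alpha$ with $c_+\notin\alpha$ whose reflection lies in
$\langle s^\perp\rangle$. By Fact \ref{fact-rgd} (iii), we have $D_0\leq D$. The group
$D_0U$ stabilizes $R$. For each panel of $R$ meeting $\Sigma_+$, it contains one of the
two associated root groups. Induction along galleries from $c_+$, using Fact
\ref{fact-rgd} (i), therefore gives
\begin{equation}
\label{eq-wall}
R=D_0U.(R\cap\Sigma_+).
\end{equation}

The $s$-panels of $R$ meeting $\Sigma_+$ are on the boundary of $\alpha_s$, so $U$
stabilizes them. By (\ref{eq-wall}), every $s$-panel of $R$ is a $D_0$-translate of one
of these. Since $D_0$ commutes with $U$, this proves (i).

Let $\gamma\in U_-$ stabilize $R$. Write $\gamma.c_+=\gamma'.y$ with $\gamma'\in D_0U$
and $y\in\Sigma_+$. Then $y$ is opposite $c_-$, so $y=c_+$ and $\gamma=\gamma'$. Thus
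$\Stab_{U_-}(R)=D_0U$, in which $D_0$ has finite index.

If $d\in D$, then the panel $d.\pi$ is $\Lambda_s$-invariant. Its projection to $\pi$ is
$\Lambda_s$-invariant too, hence is all of $\pi$. By Fact \ref{fact-rab} (i), we get
$d.R=R$. The permutation of the blocks $b_x$ induced by $d$ commutes with a
$2$-transitive group of degree at least $3$, so it is trivial. This proves (ii).

Let $N_n$ be the fixator in $U_-$ of the ball $B(c_-,n)$ of $\Delta_-$. It has finite
index. If $\gamma\in U_-\setminus D$, there are $\lambda\in\Lambda_s$ and a chamber
$y\in\Delta_-$ with $\gamma\lambda.y\neq\lambda\gamma.y$. For large $n$, every element of
$\gamma N_n$ agrees with $\gamma$ on $y$ and on $\lambda.y$, and so lies outside $D$.
Hence each coset $\gamma^{-1}D\neq D$ is disjoint from $N_n$ for large $n$. By (ii), the
set $\{\gamma\in U_-\mid\gamma.R\in\mathcal R\}$ is a finite union of left cosets of $D$.
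This proves (iii).
\qed

\subsection{Twisting along walls}
\label{ss-twist}

\begin{prop}
\label{prop-twist}
Let $\sigma$ be a permutation of $\pi$ fixing $x_0$, and let $Y$ be a finite subset of
$X_s(x_0)$. Then there is a type-preserving $h\in C$ which induces $\sigma$ on $\pi$ and
fixes $Y$ pointwise.
\end{prop}

{\it Proof.~}
For $x\in\pi$, choose $a_x\in U$ with $a_x.x=\sigma(x)$, taking $a_{x_0}=1$. Let
$\mathcal R$ consist of $R$ and the walls on the geodesics of $\mathcal T_s$ from $R$ to
the blocks meeting $Y$. Let $N$ be given by Lemma \ref{lemma-wall} (iii). Then
$\Stab_N(R)\leq D$ and $N.R\cap\mathcal R=\{R\}$.

\vskip 3mm

(1) {\it Definition of $h$.}
To each pair $(b,R')$ of a block and an adjacent wall we attach an element
$t(b,R')\in U_-$ stabilizing $R'$. We set
$$t(\gamma.b_x,\gamma.R):=\gamma a_x\gamma^{-1}\quad(\gamma\in N,\ x\in\pi),
\qquad t(b,R'):=1\quad\hbox{if }R'\notin N.R.$$
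This is well defined, because $\Stab_N(R)$ stabilizes each $b_x$ and commutes with each
$a_x$. Since $\mathcal T_s$ is a tree, there is a unique map $\eta$ from its vertices to
$U_-$ such that $\eta(R)=1$ and
\begin{equation}
\label{eq-eta}
\eta(b)=\eta(R')\,t(b,R')
\end{equation}
for all adjacent pairs. The blocks partition the set of chambers, and we let $h$ act as
$\eta(b)$ on each block $b$.

\vskip 3mm

(2) {\it $h$ is an automorphism.}
By Lemma \ref{lemma-wall} (i), the map of $R$ which acts as $a_x$ on $b_x\cap R$ is
$\sigma\times{\rm id}$ in the product decomposition. So on any wall $R'$, the map $h$ is
a type-preserving automorphism of $R'$ followed by $\eta(R')$. Thus $h$ maps each block
isomorphically onto a block, and each wall isomorphically onto a wall.

The induced map of the tree $\mathcal T_s$ is locally bijective, hence bijective. So $h$
is a bijection on chambers. Every panel lies in a block or in a wall, so $h$ maps it onto
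a panel of the same type. Therefore $h\in\Aut^\circ(\Delta_+)$. By construction $h$
induces $\sigma$ on $\pi$. It fixes $Y$ pointwise because $a_{x_0}=1$ and
$N.R\cap\mathcal R=\{R\}$.

\vskip 3mm

(3) {\it $h$ commensurates $U_-$.}
For $\gamma\in N$, we have $t(\gamma.b,\gamma.R')=\gamma\,t(b,R')\gamma^{-1}$. So the map
$y\mapsto\eta(\gamma.y)\gamma$ also satisfies (\ref{eq-eta}), and it equals $\lambda\eta$
for a constant $\lambda\in U_-$. This means that $h\gamma=\lambda h$. Hence
$hNh^{-1}\leq U_-$.

The bijection $h$ preserves each $U_-$-orbit of chambers, in particular the free orbit
$U_-.c_+$. So $hNh^{-1}$ and $N$ have the same number of orbits on $U_-.c_+$, that is,
the same finite index in $U_-$. Thus $h\in C$.
\qed\vskip 3mm

{\it Proof of Theorem \ref{th-twin}.~}
Let $H$ be the closure of $C\cap\Aut^\circ(\Delta_+)$. Apply Proposition
\ref{prop-twist} to finite sets $Y$ exhausting $X_s(x_0)$. The stabilizer of $x_0$ is
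compact, so the resulting elements accumulate at an element of $H$ which induces $\sigma$
and fixes $X_s(x_0)$ pointwise. This holds for every $s$ and $\sigma$, and $H$ contains
the chamber-transitive group $\Lambda$. Lemma \ref{lemma-generate} gives
$H=\Aut^\circ(\Delta_+)$.
\qed

\subsection{Examples}

\begin{example}\rm
Theorem \ref{th-twin} applies to every Kac--Moody group over a finite field with
right-angled Weyl group, and to the Fuchsian twin buildings of B. R\'emy and M. Ronan
\cite{RR}. Among twin trees it covers those excluded in \cite[Section 3.4]{AR}, such as
the trees of ${\rm SU}_3({\bf F}_q[t,t^{-1}])$ and of the non-spherical rank $2$
Kac--Moody groups with a Cartan entry equal to $-1$.
\end{example}

\begin{example}\rm
\label{ex-type}
The groups ${\bf F}_5^\times\ltimes{\bf F}_5$ and ${\rm PSL}_2({\bf F}_4)$ define Moufang
sets with five points, whose root groups are $\Zz/4$ and $(\Zz/2)^2$. The construction of
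J. Tits recalled in \cite[Section 3.4]{AR} turns them into a $5$-regular Moufang twin
tree satisfying (Comm). The associated lattice is directly split, and its groups $U_i$
alternate between these two groups. By Corollary \ref{cor-Nagao}, the closure of its
commensurator is $G^\circ$, and not $G$.
\end{example}

\begin{example}\rm
Take $H_0=1$, $\Gamma_0=\Zz/5$, and each $U_i$ equal to $\Zz/4$ or $(\Zz/2)^2$. This
defines a directly split lattice of the $5$-regular tree. If the sequence $(U_i)$ is not
eventually periodic, then $\overline{C(\Gamma)}=L$. So both alternatives of the dichotomy
in \cite[Section 2.5]{AR} occur, on the same tree and for the same edge-indexed ray.
\end{example}

\begin{example}\rm
Let $\Gamma$ be any non-uniform lattice of ${\rm PGL}_2\bigl({\bf F}_q(\!(t)\!)\bigr)$,
acting on the Bruhat--Tits tree. It is geometrically finite, by
\cite[Theorem 6.1]{Lub}. Each cusp group is a torsion subgroup of a Borel subgroup, so it
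has a finite index subgroup $N$ which is an ${\bf F}_p$-vector space, $p$ being the
characteristic. For large $n$ we can write
$N\cap\Gamma_{x_n}=(N\cap\Gamma_{x_{n-1}})\oplus V_n$ with $|V_n|=q$. Shifting the $V_n$
shows that $1$ is a period. By Remark \ref{rk-rf} and Theorem \ref{th-gf}, the
commensurator of $\Gamma$ is dense in the full automorphism group of the tree. This
extends the theorem of \cite{Moz} to all non-uniform lattices of
${\rm PGL}_2\bigl({\bf F}_q(\!(t)\!)\bigr)$, including the non-arithmetic ones
constructed in \cite{Lub}.
\end{example}

\end{document}
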